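\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\tr}{\mathcal{T}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\step}[2]{\smallskip\noindent{\it\underline{Step #1}. #2}.}

\begin{document}

\title{On the Quantum Boltzmann Equation\\ near Vacuum in a Periodic Box}
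\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the hard-sphere Boltzmann equation on $\T^3$ for fermions, bosons and classical particles. We prove that the vacuum is stable: every nonnegative datum in a small ball of a weighted Sobolev space generates a unique global solution, which stays small and converges exponentially to a Maxwellian. This follows from a global existence theorem for bounded data without regularity, in which the mean free path has to exceed only a fixed power of the normalized amplitude. Relative to their mass, the data may be far from every Maxwellian and from every spatially homogeneous state.

\smallskip
\textbf{Keywords: fermions; bosons; vacuum; periodic box; phase mixing}
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Problem Setup}

Let $\T^3=\R^3/\mathbb Z^3$. The unknown $F(t,x,v)\geq0$ is a particle density on $\R_+\times\T^3\times\R^3$, and it solves
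\begin{equation}\label{eq}
\partial_tF+v\cdot\nabla_xF=Q_\theta[F],\qquad F(0,x,v)=F_0(x,v),
\end{equation}
where
\begin{equation}\label{Q}
Q_\theta[F]=\int_{\R^3}\int_{\Sp^2}q\Big[F(u')F(v')\big(1+\theta F(u)+\theta F(v)\big)-F(u)F(v)\big(1+\theta F(u')+\theta F(v')\big)\Big]\ud\omega\ud u .
\end{equation}
Here $q=|\omega\cdot(v-u)|$, $u'=u+\omega(\omega\cdot(v-u))$ and $v'=v-\omega(\omega\cdot(v-u))$. The values $\theta=-1,0,1$ describe fermions, classical particles and bosons. The equilibria that concern us are the Maxwellians
\begin{equation}\label{maxw}
\mu_\theta(v)=\frac1{\varrho\,e^{c|v-u_0|^2}-\theta},\qquad \varrho>1,\quad c>0,\quad u_0\in\R^3.
\end{equation}

Set $\br v=(1+|v|^2)^{1/2}$ and $\nm F_k=\operatorname{ess\,sup}\br v^k|F|$, and let $L^\infty_k$ be the corresponding space. A \emph{solution} is a nonnegative function that is bounded in $L^\infty_k$ on bounded time intervals and satisfies \eqref{eq} in integral form along almost every characteristic.

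We ask whether small data generate global solutions.

\subsection{Background and Modelling}

Denote the mass by $m=\iint F_0\ud x\ud v$, and put $F(t,x,v)=mf(mt,x,v)$. Then $f$ has mass one and solves
\begin{equation}\label{scaled}
\tr f=Q_\vt[f],\qquad \tr:=\partial_t+\e^{-1}v\cdot\nabla_x,\qquad \e=m,\quad \vt=\theta m .
\end{equation}
The mean free path is of order $1/\e$. What this implies depends on the domain.
\begin{itemize}
\item In $\R^3$, a small localized cloud disperses and most particles never collide. The collision term is a perturbation for all time.
\item In $\T^3$, the mean density stays equal to $m$ and particles keep colliding. On the time scale of \eqref{scaled} the collision term is of order one, and $f_0$ is an arbitrary profile.
\end{itemize}
Small data in $\T^3$ thus lead to a large-data problem for \eqref{scaled}.

\subsection{Motivation and Previous Results}

Global existence near the vacuum in $\R^3$ is due to Illner--Shinbrot \cite{IS} for the classical equation. Luk \cite{Luk} proved a counterpart for the Landau equation with moderately soft potentials. Ouyang--Wu \cite{OW} treated $\theta=\pm1$, near the vacuum in $\R^3$ and near a Maxwellian in both $\R^3$ and $\T^3$. They leave aside the periodic problem near the vacuum, and they point out that their dispersive argument does not reach it \cite[Section 1.4.2]{OW}.

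On $\T^3$, the known unique global solutions of the classical equation start close to a special solution.
\begin{itemize}
\item Ukai \cite{Ukai} and Guo \cite{Guo02,Guo10} perturb a Maxwellian.
\item Arkeryd--Esposito--Pulvirenti \cite{AEP} and Gualdani--Mischler--Mouhot \cite{GMM} perturb a spatially homogeneous solution.
\item Duan--Huang--Wang--Yang \cite{DHWY} allow large amplitudes, provided that the relative entropy and the $L^1_xL^\infty_v$ distance to a fixed Maxwellian are small.
\end{itemize}
The smallness thresholds depend on the reference solution, so these results do not cover a neighborhood of zero. Phase mixing at large mean free path is used for related equations in \cite{BCD,CLN}, again near a Maxwellian.

For large data there are global weak solutions when $\theta=0$ \cite{DL} or $\theta=-1$ \cite{Dol,Lions3}. In the fermionic case, uniqueness is proved in \cite{Dol} for integrable kernels, which excludes hard spheres. In the classical case, uniqueness of weak solutions on $\T^3$ fails for some unbounded data \cite{OAI}. Golding--Henderson \cite{GH} recently obtained global smooth solutions of the Landau--Fermi--Dirac equation with Coulomb potential, by an estimate specific to that potential. In the opposite direction, smooth solutions of the classical equation can blow up for kernels harder than hard spheres \cite{JSWZZ}, and bounded solutions for bosons can blow up \cite{EV}.

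To our knowledge, the stability of the vacuum on $\T^3$ has been open for each of the three values of $\theta$.

\subsection{Main Results}

In both theorems, $\theta\in\{-1,0,1\}$, $F_0\geq0$, and $m>0$ is the mass of $F_0$.

\subsubsection{Near the Vacuum}

Denote
\[
\nm{F_0}_{X^N}=\sum_{|\alpha|\leq N}\nm{\br v^N\partial^\alpha_{x,v}F_0}_{L^2(\T^3\times\R^3)} .
\]

\begin{theorem}[Stability of the Vacuum]\label{thm:vac}
There is an integer $N$ with the following property. For every $A>0$ there is $m_0>0$ such that, if $\nm{F_0}_{X^N}\leq A$ and $m\leq m_0$, then \eqref{eq} has a unique global solution in $L^\infty_{20}$. It satisfies
\[
0\leq F(t,x,v)\leq m^{99/100}\br v^{-20}\qquad\text{for all }t\geq0,
\]
and it converges exponentially in $L^\infty_{19}$ to a Maxwellian \eqref{maxw}. In particular, this holds for all nonzero $F_0\geq0$ in a sufficiently small ball of $X^N$ centered at zero.
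\end{theorem}

\subsubsection{Bounded Data}

Write $\bar F=\int_{\T^3}F\ud x$.

\begin{theorem}[Large Mean Free Path]\label{thm:main}
For every $k\geq20$ there is $a=a(k)\geq1$ with the following property. Suppose that, for some $\Lambda\geq2$,
\begin{equation}\label{hyp}
F_0\leq\Lambda m\br v^{-k},\qquad m\leq\Lambda^{-100a}.
\end{equation}
Then \eqref{eq} has a unique global solution in $L^\infty_k$. It conserves mass, momentum and energy, and for all $t\geq0$,
\begin{gather}
0\leq F(t,x,v)\leq\Lambda^am\br v^{-k},\label{main1}\\
\operatorname*{ess\,sup}_{x}\int_{\R^3}\br v^2|F-\bar F|(t,x,v)\ud v\leq m\Big(\Lambda^ae^{-mt/\Lambda^a}+m^{1/12}\Big).\label{main2}
\end{gather}
Moreover, there are a Maxwellian $\mu_\theta$ with the mass, momentum and energy of $F_0$, and constants $C,\lambda>0$ depending on $F_0$, such that
\begin{equation}\label{main3}
\nm{F(t)-\mu_\theta}_{k-1}\leq Ce^{-\lambda t}.
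\end{equation}
\end{theorem}

\begin{remark}
For any nonnegative $g\in L^\infty_k$, the datum $\delta g$ satisfies \eqref{hyp} for all small $\delta>0$. The profile $g$ may be discontinuous and may vanish on large sets. By reflection, Theorem \ref{thm:main} also applies in the cube $[0,\frac12]^3$ with specular walls.
\end{remark}

\begin{remark}
For fermions, \eqref{main1} implies the Pauli bound. For bosons, it rules out condensation. In the latter case, the $X^N$ bound in Theorem \ref{thm:vac} cannot be replaced by an arbitrary bound in $L^\infty_k$. Indeed, the scaling $F(t,v)\mapsto F(\lambda^{-4}t,\lambda v)$ turns a blow-up solution from \cite{EV} into one with the same initial amplitude and arbitrarily small mass.
\end{remark}

\begin{remark}
We do not treat a full ball of $L^\infty_k$. Such a ball contains data whose mass is much smaller than any power of their amplitude, and these violate \eqref{hyp}. We make no attempt to optimize $k$, $a$ or $N$.
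\end{remark}

\subsubsection{Notations}

We put $W_j=\br v^{-j}$ and $|f|_j=\int_{\R^3}\br v^j|f|\ud v$. The supremum in $\nm\cdot_j$ is over $v$ in Section \ref{sec:coll} and over $(x,v)$ afterwards. Pointwise inequalities hold almost everywhere. In Sections \ref{sec:coll} and \ref{sec:global}, the constants $C$ and $c$ depend only on $k$. In Section \ref{sec:decay} they may also depend on the solution.

\subsection{Difficulties and Ideas}

Our framework resembles that of \cite{OW} near the vacuum. One works with the mild formulation in a weighted supremum norm, where the cubic terms cost only a factor $\nm F_{L^\infty}$, and one obtains smallness from the transport operator. On $\T^3$, transport does not make the density small, but it does make the density nearly constant. We therefore seek smallness for $f-\bar f$, and we control $\bar f$ by the conservation laws and the entropy.

There are three difficulties.
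\begin{itemize}
\item Velocity averaging gives smallness in $L^2_{t,x}$, whereas a supremum bound needs information at every $x$. We first show that the collision terms are close to their homogeneous values at most points. We then use that the rays arriving at any one point sweep out the torus evenly. This gives \eqref{main2}.
\item The estimates must hold for all time. A Gronwall comparison with a homogeneous solution would lose an exponential factor. We instead prove a bound on $\nm f_k$ that depends only on the local energy and on a lower bound for the collision frequency. Both are supplied by \eqref{main2}.
\item A ball around the vacuum contains profiles with $\Lambda\to\infty$, so a theorem for each fixed profile is not enough. We keep every constant polynomial in $\Lambda$. Interpolation then shows that Sobolev data have $\Lambda\leq m^{-\delta}$ with $\delta$ small, which gives Theorem \ref{thm:vac}.
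\end{itemize}
Once global bounds are available, the solution approaches a Maxwellian $\mu$. Exponential decay then follows from the other main ingredient of \cite{OW}, the coercivity of the linearized operator with the weight $\mu(1+\vt\mu)$.

Several of our tools are classical. Pointwise bounds through plane integrals go back to Carleman \cite{Car} and Arkeryd \cite{Ark}. Lemma \ref{lem:weak} is a form of the regularity of the gain term found by Lions \cite{Lions1}, and its relation to the Radon transform is due to Wennberg \cite{Wen}. Lemma \ref{lem:transport} contains versions of velocity averaging \cite{GLPS} and of the dispersion estimate \cite{BD}. Passing from integral to pointwise bounds by iterating Duhamel's formula follows \cite{Vid,Guo10,DHWY}. In Section \ref{sec:decay} we use the change of unknown from Borsoni \cite{Bor}, and a splitting in the manner of Caflisch \cite{Caf} and \cite{GMM}.

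\subsection{Organization of the Paper}

Section \ref{sec:coll} contains the estimates for the collision operator. Section \ref{sec:global} proves global existence together with \eqref{main1} and \eqref{main2}. Section \ref{sec:decay} proves \eqref{main3} and deduces Theorem \ref{thm:vac}.

\section{Properties of the Collision Operator}\label{sec:coll}

\subsection{Gain and Loss}

Fix $k\geq20$ and $|\vt|\leq1$. Write $Q_\vt[f]=G[f]-fL[f]$, where
\begin{align*}
G[f]&=\iint q\,f(u')f(v')\big(1+\vt f(u)+\vt f(v)\big)\ud\omega\ud u,\\
L[f]&=\iint q\,f(u)\big(1+\vt f(u')+\vt f(v')\big)\ud\omega\ud u .
\end{align*}
Their classical counterparts are
\[
Q^+(f,g)=\iint q\,f(v')g(u')\ud\omega\ud u,\qquad \nu[f]=2\pi\int|v-u|f(u)\ud u .
\]
We call $f$ \emph{dilute} if $f\geq0$ and $|\vt|f\leq\frac1{10}$. For dilute $f$,
\begin{equation}\label{dilute}
0\leq G[f]\leq\tfrac65Q^+(f,f),\qquad \tfrac45\nu[f]\leq L[f]\leq\tfrac65\nu[f].
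\end{equation}

Let $\Pi(v,y)$ be the plane through $v$ that is orthogonal to $y-v$. Carleman's representation \cite{Car} reads
\begin{equation}\label{carleman}
\iint q\,\Phi(v',u')\ud\omega\ud u=2\int_{\R^3}\frac{\ud y}{|y-v|}\int_{\Pi(v,y)}\Phi(y,z)\ud S(z).
\end{equation}
Both sides are unchanged when the two arguments of $\Phi$ are exchanged. In particular, $Q^+$ is symmetric. On a plane $\Pi$ at distance $p$ from the origin,
\begin{equation}\label{plane}
\int_\Pi W_j\ud S=\frac{2\pi}{j-2}\br p^{2-j}.
\end{equation}

\subsection{Weighted Estimates}

Put $K=10k$. Given $v$, call a velocity $y$ \emph{slow} if $|v|\geq K$ and $|y|<|v|/K$. Since $|v'|^2+|u'|^2\geq|v|^2$, the velocities $v'$ and $u'$ cannot both be slow. Hence
\[
Q^+(f,g)=Q^s(f,g)+Q^s(g,f)+Q^n(f,g),
\]
where in $Q^s$ the second function is evaluated at a slow velocity, and in $Q^n$ neither function is.

\begin{lemma}[Gain Estimates]\label{lem:gain}
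For $j\in\{k-1,k\}$,
\begin{align}
|Q^s(f,g)|&\leq\tfrac18\nm f_jW_j\,\nu[|g|],\label{slow}\\
|Q^n(f,g)|&\leq CW_{j+1}\big(\nm f_j|g|_2+\nm g_j|f|_2\big).\label{nonslow}
\end{align}
In particular, $Q^+(W_j,W_j)\leq CW_{j-1}$.
\end{lemma}

\begin{proof}
Let $y$ be slow. The sine of the angle between $v$ and $v-y$ is at most $1/K$. So the distance $p$ from $\Pi(v,y)$ to the origin satisfies $p^2\geq(1-K^{-2})|v|^2$. It follows that $\br p^{2-j}\leq1.001\br v^{2-j}$. Also $\br v^2\leq1.011|v-y|^2$, since $K\geq200$. By \eqref{carleman} and \eqref{plane},
\[
|Q^s(f,g)|\leq\frac{4\pi\cdot1.02}{j-2}\nm f_jW_j\int|v-y||g(y)|\ud y=\frac{2.04}{j-2}\nm f_jW_j\,\nu[|g|].
\]
This proves \eqref{slow}, because $j\geq19$.

If $y$ is not slow, then $\br v\leq C\br y$. Thus $W_j(y)\leq CW_j(v)$ and $|v-y|\leq C\br y^2/\br v$. Consider the part of $Q^n(f,g)$ in \eqref{carleman} where $|z-v|\leq|y-v|$. There $z$ ranges over a disc of area $\pi|y-v|^2$, so this part is at most
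\[
C\nm g_jW_j(v)\int_{y\text{ not slow}}|v-y||f(y)|\ud y\leq CW_{j+1}\nm g_j|f|_2 .
\]
The remaining part is symmetric.
\end{proof}

\begin{corollary}\label{cor:gain}
Let $f$ be dilute. Then
\begin{equation}\label{Gbound}
G[f]\leq\nm f_kW_k\Big(\tfrac12L[f]+C\br v^{-1}|f|_2\Big).
\end{equation}
If $\nm f_k,\nm{\tilde f}_k\leq M$ with $M\geq1$, and $d=f-\tilde f$, then
\begin{equation}\label{diff}
\big|G[f]-G[\tilde f]\big|+MW_k\big|L[f]-L[\tilde f]\big|\leq\Big(\tfrac12L[f]+CM^2\Big)\nm d_{k-1}W_{k-1}.
\end{equation}
\end{corollary}

\begin{proof}
The first bound follows from \eqref{dilute} and Lemma \ref{lem:gain}, since $\frac65\cdot2\cdot\frac18\nu[f]\leq\frac12L[f]$.

For the second, use
\[
f(v')f(u')-\tilde f(v')\tilde f(u')=d(v')f(u')+\tilde f(v')d(u'),
\]
with the roles of $v'$ and $u'$ exchanged when $v'$ is slow. This gives
\begin{align*}
\big|G[f]-G[\tilde f]\big|\leq{}&\tfrac{12}5Q^s(|d|,f)+\tfrac{12}5Q^s(|\tilde f|,|d|)\\
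&+\tfrac65Q^n(f+|\tilde f|,|d|)+2\nm d_{L^\infty}Q^+(|\tilde f|,|\tilde f|).
\end{align*}
The first term is at most $\frac12L[f]\nm d_{k-1}W_{k-1}$ by \eqref{slow} with $j=k-1$. The other terms are at most $CM^2\nm d_{k-1}W_{k-1}$, where we take $j=k$ in the second and the fourth. Finally, $|L[f]-L[\tilde f]|\leq CM\br v\nm d_{k-1}$.
\end{proof}

\subsection{Estimates in Weak Norms}

\begin{lemma}\label{lem:weak}
If $\nm f_k,\nm g_k\leq M$, then for almost every $v$,
\begin{gather}
|Q^+(f,g)|+M|\nu[g]|\leq C\br vM^{3/2}\nm g_{H^{-1}(\R^3)}^{1/2},\label{weak}\\
|Q^+(f,f)|\leq C\br vM^{5/6}|f|_2^{7/6}.\label{sublinear}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal Rg(\omega,p)$ be the integral of $g$ over the plane $\{z\cdot\omega=p\}$. In polar coordinates centered at $v$, \eqref{carleman} becomes
\[
Q^+(f,g)(v)=2\int_{\Sp^2}f_v(\omega)\,\mathcal Rg(\omega,v\cdot\omega)\ud\omega,\qquad f_v(\omega)=\int_0^\infty f(v+r\omega)r\ud r .
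\]
The Cauchy--Schwarz inequality with the weight $\br r$ gives $\nm{f_v}_{L^2(\Sp^2)}\leq C\br v\nm{\br\cdot f}_{L^2}$. The Fourier transform of $\mathcal Rg(\omega,\cdot)$ is $r\mapsto\hat g(r\omega)$. Therefore
\begin{equation}\label{radon}
|Q^+(f,g)(v)|\leq C\br v\nm{\br\cdot f}_{L^2}[g],\qquad [g]:=\Big\Vert\int_\R|\hat g(r\omega)|\ud r\Big\Vert_{L^2(\Sp^2)} .
\end{equation}

For $R>0$, the range $|r|\leq R$ contributes at most $CR\nm g_{L^1}$ to $[g]$. By the Cauchy--Schwarz and Plancherel formulas, the range $|r|\geq R$ contributes at most $CR^{-1/2}\nm g_{L^2}$. For $R\geq1$, the range $R^{-1}\leq|r|\leq R$ similarly contributes at most $CR^{1/2}\nm g_{H^{-1}}$.

Since $\nm f_{L^2}^2\leq M|f|_0$, the first two bounds with $R=(M/|f|_0)^{1/3}$ give $[f]\leq CM^{1/3}|f|_0^{2/3}$. Together with $\nm{\br\cdot f}_{L^2}^2\leq M|f|_2$, this proves \eqref{sublinear}.

Next put $\gamma=c\nm g_{H^{-1}}/M$, with $c$ so small that $\gamma\leq1$. Splitting at $|r|=\gamma$ and $|r|=1/\gamma$ gives $[g]\leq CM\gamma^{1/2}$. This bounds $Q^+(f,g)$ in \eqref{weak}.

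For $\nu[g]$, multiply $|v-u|$ by a smooth cutoff to $|u|\leq2R$ that equals one on $|u|\leq R$. The product has $H^1_u$ norm at most $C\br vR^{5/2}$ for $R\geq1$. Hence
\[
|\nu[g]|\leq CM\br v\big(R^{5/2}\gamma+R^{4-k}\big),
\]
and we take $R=\gamma^{-1/5}$.
\end{proof}

\section{Global Stability of the Vacuum}\label{sec:global}

We work with \eqref{scaled}, assuming
\begin{equation}\label{data}
0\leq f_0\leq\Lambda W_k,\qquad \iint f_0\ud x\ud v=1,\qquad \Lambda\geq2,\qquad|\vt|\leq\e\leq1.
\end{equation}

\subsection{Mild Formulation and Local Solutions}

Suppose that $\tr\phi+\ell\phi=S$, where $\ell\geq0$ and $|S|\leq(\alpha\ell+\beta)W_j$ for constants $\alpha,\beta$. Duhamel's formula gives
\begin{equation}\label{duhamel}
\frac{|\phi(t,x,v)|}{W_j(v)}\leq\nm{\phi(0)}_j+\alpha+\beta\int_0^te^{-\int_s^t\ell}\ud s ,
\end{equation}
where $\ell$ is integrated along the characteristic through $(t,x,v)$.

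For dilute $f$, put $h=f/(1+\vt f)$ and define
\begin{align*}
\cH(f)&=\iint\mathfrak s(f)\ud x\ud v,\qquad \mathfrak s(f)=f\log f-\vt^{-1}(1+\vt f)\log(1+\vt f),\\
D(h)&=\iiiint q\Big(\sqrt{h(v')h(u')}-\sqrt{h(v)h(u)}\Big)^2\ud\omega\ud u\ud v\ud x .
\end{align*}
For $\vt=0$ we read $\mathfrak s(f)=f\log f-f$. In all cases $\mathfrak s'(f)=\log h$ and $|\mathfrak s(f)-f\log f|\leq2f$.

\begin{theorem}[Local Well-Posedness]\label{thm:local}
Let $M\geq1$ and $|\vt|M\leq\frac1{10}$. If $f_0\geq0$ and $\nm{f_0}_k<M/3$, then \eqref{scaled} has a unique solution on $[0,cM^{-2}]$, and $0\leq f\leq MW_k$. It conserves mass, momentum and energy, and
\begin{equation}\label{H}
\cH(f(t))+\frac12\int_0^tD(h(s))\ud s\leq\cH(f_0).
\end{equation}
\end{theorem}

\begin{proof}
Start from $f^0=0$ and solve
\[
\tr f^{n+1}+L[f^n]f^{n+1}=G[f^n],\qquad f^{n+1}(0)=f_0 .
\]
If $0\leq f^n\leq MW_k$, then $f^n$ is dilute, so $f^{n+1}\geq0$. By \eqref{Gbound} and \eqref{duhamel},
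\[
\nm{f^{n+1}(t)}_k\leq M/3+M/2+CM^2t\leq M .
\]
The difference $d^{n+1}=f^{n+1}-f^n$ satisfies
\[
\tr d^{n+1}+L[f^n]d^{n+1}=G[f^n]-G[f^{n-1}]-f^n\big(L[f^n]-L[f^{n-1}]\big).
\]
By \eqref{diff} and \eqref{duhamel}, the iteration contracts in $L^\infty_tL^\infty_{k-1}$ with factor $\frac12+CM^2t\leq\frac34$. The limit is a solution. The same estimate gives continuous dependence on $f_0$ in $L^\infty_{k-1}$. It also gives uniqueness, since \eqref{diff} does not require $\tilde f$ to be dilute.

The gain and loss terms are bounded by $CM^2W_{k-1}$. So the usual symmetrization \cite[Section 2.1]{OW} is justified and gives the conservation laws.

To prove \eqref{H}, first replace $f_0$ by $f_0+\eta e^{-|v|^2}$ with $\eta>0$ small. Then $f\geq\eta e^{-|v|^2-CMt\br v}$, so $|\log h|$ grows at most quadratically and is an admissible test function. Symmetrization gives
\[
\frac{\mathrm d}{\mathrm dt}\cH(f)=-\frac14\iiiint q\,J\,(X-Y)\log\frac XY .
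\]
Here $X=h(v')h(u')$, $Y=h(v)h(u)$, and $J\geq(9/10)^4>\frac12$ is the product of the four factors $1+\vt f$. We use $(X-Y)\log(X/Y)\geq4(\sqrt X-\sqrt Y)^2$ and let $\eta\to0$. Dominated convergence and Fatou's lemma give \eqref{H}.
\end{proof}

\subsection{Transport Estimates}

\begin{lemma}\label{lem:transport}
(1) If $\tr\phi=S$ on $[t_0,t_1]$, then
\begin{equation}\label{mixing}
\nm{\phi-\bar\phi}_{L^2([t_0,t_1]\times\T^3;H^{-1}_v)}\leq C\sqrt\e\Big(\nm{\phi(t_0)}_{L^2}+\int_{t_0}^{t_1}\nm{S(t)}_{L^2}\ud t\Big).
\end{equation}
(2) If $\psi\geq0$ on $\T^3$ and $\sigma>0$, then for every $x$,
\begin{equation}\label{rays}
\int_{\R^3}W_4(v)\psi(x-\sigma v)\ud v\leq C(1+\sigma^{-3})\int_{\T^3}\psi .
\end{equation}
\end{lemma}

\begin{proof}
(1) Let $S=0$ and $t_0=0$. The Fourier transform in $(x,v)$ satisfies $\hat\phi(t,\xi,\eta)=\hat\phi(0,\xi,\eta+t\xi/\e)$. For $\xi\in2\pi\mathbb Z^3\setminus\{0\}$ and any $\eta$,
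\[
\int_\R\br{\eta-t\xi/\e}^{-2}\ud t\leq\frac{\pi\e}{|\xi|}.
\]
Plancherel's formula gives \eqref{mixing}. The general case follows from Duhamel's formula and Minkowski's inequality.

(2) Tile $\R^3$ by cubes of side $\min(1,1/\sigma)$. On each cube, $W_4$ is comparable to a constant and $v\mapsto x-\sigma v$ is injective into $\T^3$. The average of $\psi(x-\sigma v)$ over a cube is therefore at most $\max(1,\sigma^{-3})\int\psi$. Summing over the cubes gives \eqref{rays}.
\end{proof}

\subsection{A Conditional Bound}

The next estimate is independent of $\e$ and of the length of the time interval.

\begin{lemma}\label{lem:cond}
Let $f$ be a dilute solution on $[0,T]$ with data \eqref{data}. Suppose that, for some $P\geq\Lambda$,
\[
|f(t,x)|_2\leq P\quad\text{for }0\leq t\leq T,\qquad \nu[f]\geq P^{-1}\quad\text{for }P\leq t\leq T.
\]
Then $\sup_{t\leq T}\nm{f(t)}_k\leq CP^{12k+30}$.
\end{lemma}

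\begin{proof}
Let $X=\sup_{t\leq T}\nm{f(t)}_k<\infty$ and $R\geq1$. We use \eqref{Gbound} for $|v|>R$, and \eqref{dilute} with \eqref{sublinear} for $|v|\leq R$. This gives
\[
\frac{G[f]}{W_k}\leq\frac X2L[f]+\frac{CPX}R+CR^{k+1}P^{7/6}X^{5/6}.
\]
The lower bound on $\nu[f]$ implies $\int_0^t\exp(-\int_s^tL[f])\ud s\leq3P$ along almost every characteristic. By \eqref{duhamel},
\[
X\leq\Lambda+\frac X2+\frac{CP^2X}R+CR^{k+1}P^{13/6}X^{5/6}.
\]
Choose $R$ to be a large multiple of $P^2$. Then $X\leq4\Lambda+CP^{2k+5}X^{5/6}$, and the claim follows.
\end{proof}

\subsection{Spatial Homogenization}

In this subsection $f$ is a solution on $[0,T]$ with data \eqref{data}. We assume that it satisfies the conservation laws, \eqref{H}, and
\begin{equation}\label{boot}
0\leq f\leq MW_k,\qquad M\geq\Lambda,\qquad \e\leq M^{-100}.
\end{equation}
In particular, $f$ is dilute.

\begin{lemma}[Non-Concentration]\label{lem:nonconc}
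There is $b=b(k)\geq1$ such that, with $r=\Lambda^{-b}$,
\[
|\bar f(t)|_2\leq C\Lambda,\qquad \int_{|u-v|\leq r}\bar f(t,u)\ud u\leq\frac12\qquad\text{for all }t\leq T,\ v\in\R^3.
\]
Consequently $\nu[\bar f]\geq r$.
\end{lemma}

\begin{proof}
The first bound is conservation of mass and energy. By Jensen's inequality and \eqref{H},
\[
\int\bar f\log\bar f\ud v\leq\iint f\log f\ud x\ud v\leq\log\Lambda+4 .
\]
Let $\gamma(v)=(\pi\Lambda)^{-3/2}e^{-|v|^2/\Lambda}$. The two bounds give $\int\bar f\log(\bar f/\gamma)\leq C\log\Lambda$.

For a ball $B$ of radius $r$, put $p=\int_B\bar f$ and note that $\int_B\gamma\leq r^3$. Jensen's inequality on $B$ and on its complement gives
\[
p\log(r^{-3})-\log2\leq\int\bar f\log(\bar f/\gamma)\leq C\log\Lambda .
\]
Hence $p\leq\frac12$ if $b$ is large.
\end{proof}

\begin{lemma}[Pointwise Homogenization]\label{lem:hom}
For $t\leq T$ and almost every $x$,
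\begin{equation}\label{hom}
|f(t,x)-\bar f(t)|_2\leq C\Lambda e^{-rt}+Cr^{-1}M^3\e^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
Put $g=f-\bar f$ and
\begin{align*}
\cE&=Q_\vt[f]-Q^+(\bar f,\bar f)+\nu[\bar f]f\\
&=Q^+(f+\bar f,g)-\nu[g]f+\big(Q_\vt[f]-Q_0[f]\big).
\end{align*}
Subtracting the spatial average from \eqref{scaled}, we find
\begin{equation}\label{geq}
\tr g+\nu[\bar f]g=\cE-\bar\cE .
\end{equation}

\step{1}{Size of the error} Define
\[
\beta(t,x)=M^{-1}\nm{g(t,x)}_{H^{-1}_v}+\e ,
\]
so that $\beta\leq C$. The cubic terms satisfy
\[
|Q_\vt[f]-Q_0[f]|\leq C\e M^3\br v\leq C\e^{1/2}M^2\br v .
\]
With \eqref{weak}, this gives $|\cE|\leq CM^2\br v\beta^{1/2}$. Lemma \ref{lem:gain} gives $|\cE|\leq CM^2W_{k-1}$. Taking the geometric mean and using $k\geq20$,
\begin{equation}\label{Ebound}
|\cE(t,x,v)|\leq CM^2W_9(v)\,\beta(t,x)^{1/4}.
\end{equation}

\step{2}{Smallness on average} Let $I\subset[0,T]$ be an interval of length at most one. We have $\nm f_{L^2}\leq CM$ and $\nm{Q_\vt[f]}_{L^2}\leq CM^2$. By \eqref{mixing}, $\int_I\int_{\T^3}\beta\leq CM\sqrt\e$. H\"older's inequality gives
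\begin{equation}\label{betaav}
\int_I\int_{\T^3}\beta^{1/4}\ud x\ud t\leq CM^{1/4}\e^{1/8}.
\end{equation}

\step{3}{Smallness at each point} Put $\psi=\beta^{1/4}+\int_{\T^3}\beta^{1/4}\ud x$. We integrate \eqref{geq} along characteristics, using $\nu[\bar f]\geq r$ and \eqref{Ebound}. Then we multiply by $\br v^2$ and integrate in $v$. This gives
\[
|g(t,x)|_2\leq C\Lambda e^{-rt}+CM^2\int_0^te^{-r(t-s)}\int_{\R^3}W_7(v)\,\psi\Big(s,x-\frac{t-s}\e v\Big)\ud v\ud s .
\]
The times with $t-s\leq\e$ contribute at most $CM^2\e$. For $t-s\geq\e$, \eqref{rays} bounds the inner integral by $C\int_{\T^3}\psi(s,y)\ud y$. We apply \eqref{betaav} on consecutive unit intervals and use $\sum_{n\geq0}e^{-rn}\leq C/r$. This proves \eqref{hom}.
\end{proof}

\subsection{Global Well-Posedness}

\begin{theorem}\label{thm:global}
There is $a=a(k)$ such that the following holds. Assume \eqref{data}, put $M=\Lambda^a$, and let $\e\leq M^{-100}$. Then \eqref{scaled} has a unique global solution. It conserves mass, momentum and energy, it satisfies \eqref{H} from every initial time, and
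\begin{equation}\label{global}
0\leq f\leq\frac M4W_k,\qquad |f(t,x)-\bar f(t)|_2\leq Me^{-t/M}+\e^{1/12}.
\end{equation}
\end{theorem}

\begin{proof}
Since $\Lambda\geq2$, any quantity $C\Lambda^{C}$ with $C=C(k)$ is at most $M/4$ once $a$ is large. Theorem \ref{thm:local} therefore gives a solution satisfying \eqref{boot} on $[0,cM^{-2}]$.

Suppose that the solution, with the conservation laws, \eqref{H} and \eqref{boot}, has been constructed on $[0,T]$. The last term in \eqref{hom} is at most
\[
M^4\e^{1/8}\leq\e^{1/12}\leq\tfrac18 .
\]
This proves the second bound in \eqref{global} on $[0,T]$. With Lemma \ref{lem:nonconc}, it also gives $|f(t,x)|_2\leq C\Lambda$.

For $t\geq r^{-1}\log(C\Lambda)$, \eqref{hom} gives $|f-\bar f|_0\leq\frac14$. By Lemma \ref{lem:nonconc}, $f(t,x,\cdot)$ then has mass at least $\frac14$ outside each ball of radius $r$. Hence $\nu[f]\geq r$ at those times.

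Lemma \ref{lem:cond} now applies with $P=C\Lambda^{b+1}$, where neither $C$ nor $b$ depends on $a$. For large $a$,
\[
\sup_{t\leq T}\nm{f(t)}_k\leq C\Lambda^{(b+1)(12k+30)}\leq\frac M4 .
\]
Theorem \ref{thm:local} extends the solution to $[0,T+cM^{-2}]$, with the same properties. Induction completes the proof.
\end{proof}

Returning to $F(t,x,v)=mf(mt,x,v)$, we have proved all of Theorem \ref{thm:main} except \eqref{main3}.

\section{Convergence to the Maxwellian}\label{sec:decay}

Let $f$ be the solution in Theorem \ref{thm:global}. From now on, constants may depend on $f$, $\e$ and $M$.

\subsection{Identification of the Limit}

\begin{lemma}\label{lem:limit}
There is a function $\mu(v)=(\varrho e^{c|v-u_0|^2}-\vt)^{-1}\leq MW_k$, with $\varrho,c>0$, that has the mass, momentum and energy of $f_0$ and satisfies $\nm{f(t)-\mu}_{L^1}\to0$.
\end{lemma}

\begin{proof}
The entropy is bounded below, so $\int_0^\infty D(h)\ud t<\infty$. By the Cauchy--Schwarz inequality,
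\[
\nm{Q_\vt[f]}_{L^1}+\nm{Q^+(h,h)-h\nu[h]}_{L^1}\leq CD(h)^{1/2}.
\]
The function $S=\tr h=(1+\vt f)^{-2}Q_\vt[f]$ is bounded, so $\nm S_{L^2}\leq CD(h)^{1/4}$. For each $n$, choose an interval $I_n\subset[n,\infty)$ of length $n$ with $\int_{I_n}(\nm S_{L^2}+D(h))\ud t\leq1$. By \eqref{mixing}, there is $s_n\in I_n$ such that $h_n=h(s_n)$ satisfies
\[
\nm{h_n-\bar h_n}_{L^2_xH^{-1}_v}^2+D(h_n)\leq C/n .
\]

We have $h_n\leq2MW_k$. Along a subsequence, $\bar h_n$ converges weakly-$*$ and in $H^{-1}$ to some $h_\infty(v)\geq0$ of positive mass. By \eqref{weak}, $Q^+(h_n,h_n)$ and $\nu[h_n]$ converge locally in measure to $Q^+(h_\infty,h_\infty)$ and $\nu[h_\infty]>0$. Hence $h_n$ converges in $L^1$ to their quotient, which must equal $h_\infty$.

Fatou's lemma gives $D(h_\infty)=0$. A nonzero, nonnegative function of finite mass and energy with $D=0$ is a classical Maxwellian \cite{Vil}. Thus $f(s_n)\to\mu:=h_\infty/(1-\vt h_\infty)$ in $L^1$, and $\mu$ has the stated form. Its moments are those of $f_0$, and $\cH(f(s_n))\to\cH(\mu)$, by dominated convergence.

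The function $\mathfrak s'(\mu)=\log h_\infty$ is a combination of $1$, $v$ and $|v|^2$. Also $\mathfrak s''$ is bounded below by a positive constant on $(0,M]$. Therefore
\[
\cH(f(t))-\cH(\mu)=\iint\big(\mathfrak s(f)-\mathfrak s(\mu)-\mathfrak s'(\mu)(f-\mu)\big)\ud x\ud v\geq c\nm{f(t)-\mu}_{L^2}^2 .
\]
The left side is nonincreasing and tends to zero along $s_n$. The uniform tail bound turns convergence in $L^2$ into convergence in $L^1$.
\end{proof}

Since $m\mu\leq\frac1{10}$, the function $m\mu$ has the form \eqref{maxw}.

\subsection{Linear Estimates}

Write the linearization of $Q_\vt$ at $\mu$ as
\[
\cL=\cK-\ell,\qquad \ell=L[\mu]-\vt Q^+(\mu,\mu).
\]
Put $\mm=\mu(1+\vt\mu)$, and let $\nm\cdot_{\mm}$ be the norm of $L^2(\T^3\times\R^3,\mm^{-1}\ud x\ud v)$. After a translation and a dilation in $v$, the following facts are those of \cite[Section 3.1.2]{OW} for $\theta=\pm1$ and \cite[Chapter 3]{Gla} for $\theta=0$.
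\begin{enumerate}
\item[(L1)] $c\br v\leq\ell\leq C\br v$.
\item[(L2)] The operator $\mm^{-1/2}\cK\mm^{1/2}$ is bounded on $L^2_v$ and on $L^\infty_2$.
\item[(L3)] The operator $\cL$ is symmetric in $L^2_v(\mm^{-1})$, and its null space is spanned by $\mm$, $v_i\mm$ and $|v|^2\mm$. If $\mathbf P$ is the orthogonal projection onto this space, then
\[
-\int\mm^{-1}\phi\,\cL\phi\ud v\geq c\int\mm^{-1}\ell\,|\phi-\mathbf P\phi|^2\ud v .
\]
\end{enumerate}
Let $\mathbf P_0\phi=\mathbf P\bar\phi$. This depends only on the total mass, momentum and energy of $\phi$, and it commutes with the flow of $\tr\phi=\cL\phi$.

\begin{lemma}\label{lem:semigroup}
There is $\lambda_0>0$ such that, if $\tr\phi=\cL\phi$ and $\mathbf P_0\phi(0)=0$, then $\nm{\phi(t)}_\mm\leq Ce^{-\lambda_0t}\nm{\phi(0)}_\mm$.
\end{lemma}

\begin{proof}
By (L3), $\nm{\phi(t)}_\mm$ is nonincreasing and
\[
I:=\int_0^T\nm{\phi-\mathbf P\phi}_\mm^2\ud t\leq C\big(\nm{\phi(0)}_\mm^2-\nm{\phi(T)}_\mm^2\big).
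\]
The function $\psi=W_1\mm^{-1/2}\phi$ satisfies $\nm{\tr\psi}_{L^2}\leq C\nm{\phi-\mathbf P\phi}_\mm$, by (L1) and (L2). The coefficients of $\mathbf P\phi$ are integrals of $\psi$ against Schwartz functions of $v$, and they have zero spatial mean. So \eqref{mixing} gives
\[
\int_0^T\nm{\mathbf P\phi}_\mm^2\ud t\leq C_1\big(\nm{\phi(0)}_\mm^2+TI\big),
\]
with $C_1$ independent of $T$. Consequently,
\[
T\nm{\phi(T)}_\mm^2\leq C_1\nm{\phi(0)}_\mm^2+C_T\big(\nm{\phi(0)}_\mm^2-\nm{\phi(T)}_\mm^2\big).
\]
For a fixed $T>C_1$, the flow over time $T$ is a strict contraction on such data. Iteration proves the lemma.
\end{proof}

\subsection{Time Decay}

Put $j=k-1$ and $d=f-\mu$. Then
\[
\tr d+\ell d=\cN,\qquad \cN=Q_\vt[f]-Q_\vt[\mu]+\ell d .
\]

\begin{lemma}\label{lem:N}
For every $\phi\in L^\infty_j$ and $\sigma>0$,
\begin{gather}
|\cN|\leq(\tfrac12\ell+C)W_j\nm d_j,\qquad|\cK\phi|\leq(\tfrac12\ell+C)W_j\nm\phi_j,\label{N1}\\
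|\cN|\leq W_4\big(\sigma\nm d_j+C_\sigma|d|_0\big),\label{N2}\\
|\cN-\cK d|\leq C\ell W_j\nm d_j^2.\label{N3}
\end{gather}
\end{lemma}

\begin{proof}
We have
\[
\cN=G[f]-G[\mu]-f\big(L[f]-L[\mu]\big)-\vt Q^+(\mu,\mu)d ,
\]
and $Q^+(\mu,\mu)$ is bounded. So the first bound in \eqref{N1} is \eqref{diff} for the pair $(\mu,f)$. The computation that proves \eqref{diff}, applied to the linear terms, gives the second.

By the choice of $\ell$, the terms in $\cN$ in which $d$ appears only at the velocity $v$ cancel. Every remaining term has a factor $d(u)$, $d(v')$ or $d(u')$ under the integral, and its other factors are at most $CW_k$. For the factors $d(v')$ and $d(u')$ we use \eqref{carleman} and \eqref{plane}. This gives
\[
|\cN(v)|\leq C\int\big(|v-y|+|v-y|^{-1}\big)|d(y)|\ud y\leq\br v\big(\sigma'\nm d_j+C_{\sigma'}|d|_0\big)
\]
for every $\sigma'>0$. In the last step we separate the regions where $|v-y|$ is small and where $|y|$ is large. Using this for bounded $v$ and \eqref{N1} for large $v$ proves \eqref{N2}.

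Finally, $\cN-\cK d$ consists of the terms of degree two and three in $d$. Since $\nm d_j\leq C$, the bound $Q^+(W_j,W_j)\leq CW_{j-1}$ and (L1) give \eqref{N3}.
\end{proof}

Fix $0<\lambda<\min(\lambda_0,\frac1{10}\inf\ell)$. For $t\geq t_0$, denote
\[
X=\sup_{t_0\leq s\leq t}e^{\lambda(s-t_0)}\nm{d(s)}_j,\qquad Y=\sup_{t_0\leq s\leq t}e^{\lambda(s-t_0)}\nm{d(s)}_{L^1}.
\]

\begin{lemma}\label{lem:L1Linf}
We have $X\leq C\nm{d(t_0)}_j+CY$, with $C$ independent of $t_0$ and $t$. In particular, $\nm{d(t)}_j\to0$.
\end{lemma}

\begin{proof}
Let $Z=\sup_{t_0\leq s\leq t}e^{\lambda(s-t_0)}\operatorname{ess\,sup}_x|d(s,x)|_0$. Using \eqref{N1} for large $v$ and \eqref{N2} for bounded $v$, we get
\[
|\cN|\leq\ell W_j\big(\tfrac35\nm d_j+C|d|_0\big).
\]
Since $\ell/(\ell-\lambda)\leq\frac{10}9$, Duhamel's formula yields
\[
X\leq\nm{d(t_0)}_j+\tfrac23X+CZ .
\]

Next insert \eqref{N2} into Duhamel's formula and integrate in $v$. For elapsed times below $\tau$, use $|d|_0\leq C\nm d_j$. For longer elapsed times, use \eqref{rays}. This gives
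\[
Z\leq C\nm{d(t_0)}_j+C\sigma X+C_\sigma\big(\tau X+C_\tau Y\big).
\]
Choosing first $\sigma$ and then $\tau$ small proves the estimate. With $t_0=0$, it implies
\[
\nm{d(t)}_j\leq Ce^{-\lambda t}+C\sup_{s\leq t}e^{-\lambda(t-s)}\nm{d(s)}_{L^1},
\]
which tends to zero by Lemma \ref{lem:limit}.
\end{proof}

\begin{theorem}\label{thm:decay}
We have $\nm{f(t)-\mu}_{k-1}\leq Ce^{-\lambda t}$.
\end{theorem}

\begin{proof}
Let $\eta=\sup_{s\geq t_0}\nm{d(s)}_j$. It is as small as we wish when $t_0$ is large. Choose $R$ so that the factor $\frac12\ell+C$ in \eqref{N1} is at most $\frac35\ell$ for $|v|>R$.

\step{1}{The tail} Define $d_1$ by
\[
\tr d_1+\ell d_1=\mathbf 1_{|v|>R}\cK d_1+\cN-\cK d,\qquad d_1(t_0)=d(t_0).
\]
By \eqref{N1}, \eqref{N3} and Duhamel's formula, this is solved by contraction in $L^\infty_j$. For $t_0\leq s\leq t$,
\[
e^{\lambda(s-t_0)}\nm{d_1(s)}_j\leq C\big(\nm{d(t_0)}_j+\eta X\big)=:Y_1 .
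\]

\step{2}{The remainder} The function $d_2=d-d_1$ solves
\[
\tr d_2=\cL d_2+\mathbf 1_{|v|\leq R}\cK d_1,\qquad d_2(t_0)=0 .
\]
By \eqref{N1} and \eqref{duhamel}, this linear problem has at most one solution in $L^\infty_j$. By (L2), it has a solution in the smaller space $\mm^{1/2}L^\infty_2$. Hence $\nm{d_2}_\mm$ is finite.

The source term has $\nm\cdot_\mm$ norm at most $C\nm{d_1}_j$. The conservation laws give $\mathbf P_0d_2=-\mathbf P_0d_1$. Applying Lemma \ref{lem:semigroup} and Duhamel's formula to $d_2-\mathbf P_0d_2$, we obtain
\[
e^{\lambda(s-t_0)}\nm{d_2(s)}_\mm\leq CY_1 .
\]

\step{3}{Conclusion} The two steps give $Y\leq CY_1$. By Lemma \ref{lem:L1Linf},
\[
X\leq C\nm{d(t_0)}_j+C\eta X .
\]
The constants do not depend on $t_0$ or $t$. For large $t_0$ we absorb the last term, and then let $t\to\infty$.
\end{proof}

This proves \eqref{main3} and completes the proof of Theorem \ref{thm:main}.

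\begin{proof}[Proof of Theorem \ref{thm:vac}]
Take $k=20$, $a=a(20)$, $\delta=1/(100a)$ and $N>20$. Splitting the Fourier inversion formula on $\T^3\times\R^3$ at frequency $R\geq1$ gives
\[
\nm{F_0}_{L^\infty}\leq C_N\big(R^6m+R^{3-N}A\big).
\]
For $m\leq1$, choose $R=m^{-1/(N+3)}$. Then $\nm{F_0}_{L^\infty}\leq C_{N,A}m^{(N-3)/(N+3)}$. Sobolev embedding also gives $\nm{F_0}_N\leq C_NA$. Interpolating the weights,
\[
\nm{F_0}_{20}\leq C_{N,A}\,m^{\frac{N-3}{N+3}(1-\frac{20}N)}.
\]
Fix $N$, independently of $A$, so that the exponent exceeds $1-\delta/2$. For $m\leq m_0(A)$, condition \eqref{hyp} then holds with $\Lambda=m^{-\delta}\geq2$. Theorem \ref{thm:main} applies, and $\Lambda^am=m^{99/100}$. The last assertion follows by taking $A=1$ and using $m\leq C\nm{F_0}_{X^N}$.
\end{proof}

\end{document}
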